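\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Quasi-potential for the Euler equations]{Quasi-potential of the
forcing cost for the incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the infimum of the $L_1(0,T;L_2)$ norms, with $T$ free, of
the forces that drive an ideal incompressible fluid from one smooth
velocity field to another. On every smooth bounded domain or flat torus
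of dimension two or three, it depends only on the energies and momenta
of the two fields, and it vanishes when these agree. This proves the
$L_2$-controllability conjectured by Shnirelman.
\end{abstract}
\maketitle

\section{Introduction}
\label{s:1}
In a container $\Omega$ of dimension $d=2$ or $d=3$, the velocity $u$ of
an ideal fluid subject to a force $f$ obeys the Euler equations
\begin{equation}
\label{e:1.1}
u_t+u\cdot\nabla u+\nabla q=f,\qquad \dv u=0
\end{equation}
where $q$ is the pressure and $u$ is tangent to $\partial\Omega$. When
$f=0$, smooth solutions conserve the energy, and one momentum for each
continuous symmetry of $\Omega$. They also conserve infinitely many
quantities built from the vorticity. These are responsible for Arnold's
stability theorems in the plane \cite{AK} and for the lack of mixing of
the Euler flow in smooth topologies in space \cite{KKP}. They are not
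continuous in the energy norm, however, and one may ask whether any
trace of them survives under perturbations that are small only in that
norm.

In \cite{S99,S00}, Shnirelman proposed that none does. Any flow should
be convertible into any other flow with the same energy and momenta, by
a force for which $\int_0^T\|f\|_{L_2}\,dt$ is arbitrarily small,
provided $T$ may be large. He stated results of this kind, with an
outline of a construction, for plane flows in a periodic channel and in
a disc, where parallel and circular flows are available, and he raised
the question for domains without symmetry.\footnote{These two notes are
quoted from memory. No proof below depends on them, and no priority is
claimed for the statements in the channel and in the disc.} There the
conjecture has surprising consequences. For instance, a negligible force
should be able to reverse the rotation of the fluid in an almost
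circular ellipse. To our knowledge, the question has remained open for
general plane domains and in dimension three.

Two well developed theories come close to this problem. The Euler
equations are exactly controllable from the boundary \cite{C96,G00}, and
on the two-dimensional torus they are approximately controllable by
finitely many Fourier modes \cite{AS}, but the controls in these results
are not small. Convex integration \cite{DS,SW} turns subsolutions into
weak solutions with prescribed energy. The errors in that method are
small only in negative norms, so it does not provide smooth flows whose
force is small in $L_2$.

We treat the question as a quasi-potential problem, following the scheme
by which Bellettini, Caselli and Mariani \cite{BCM} computed the
quasi-potential of the entropy cost for scalar conservation laws. In
that work a balance law gives the lower bound. The matching path is
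obtained by letting the target relax to equilibrium under a dissipative
flow, reaching the equilibrium exactly at a small cost, and reversing
time. Here the balance laws are those of energy and momentum, the
dissipative flow is the Navier--Stokes flow with perfect slip, and the
equilibria are the rigid motions. We let both endpoints relax, and we
run one of the two relaxations backward.

What must be added is a cheap substitute for viscosity, which also
stores the dissipated energy and returns it during the reversed half of
the path. We use a small packet of very thin and very fast layers of
fluid, running around a figure eight. The slow fluid between the layers
guides the packet, and the reaction is a stress whose position and
orientation can be changed at will. The outcome is an explicit formula
for the quasi-potential between any two smooth fields, in any smooth
container (Theorem~\ref{t:main}). It contains Shnirelman's conjecture,
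and it implies that all conserved quantities that are Lipschitz in the
energy norm are functions of the energy and the momenta.

Several other ingredients have a history. The description of a stack of
vortex sheets by two interpenetrating fluids is due to Brenier
\cite{B97}, and oscillations of large amplitude with one phase are
studied in \cite{Ch}. Our admissible paths are the subsolutions of
\cite{DS}, written in a dual form as in \cite{B18,EL}. The idea of
producing a Reynolds stress as the time average of a single small moving
object appears in the convex integration scheme of Bru\`e, Colombo and
Kumar \cite{BCK}, and temporal correctors such as \eqref{e:u1} below are
used in \cite{CL}.

\section{Preliminaries}
\label{s:2}
Throughout, $d\in\{2,3\}$ and $\Omega$ is a bounded connected open set
with smooth boundary, either in $\bb R^d$ or in a flat $d$-dimensional
torus. The whole torus and periodic channels are allowed. We write
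$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and
the norm of $L_2(\Omega)$.

\subsection{The functional $H_T$}
Let $\mc U$ be the space of divergence free fields in
$C^\infty(\overline\Omega;\bb R^d)$ that are tangent to
$\partial\Omega$, and let $\mc H$ be its closure in $L_2$. The
orthogonal projection $P$ onto $\mc H$ has the gradients as its kernel,
and it is continuous from $C^\infty(\overline\Omega;\bb R^d)$ to
$\mc U$. For $T>0$ let $\mc X_T$ be the set of
$u\in C^\infty([0,T]\times\overline\Omega;\bb R^d)$ with $u(t)\in\mc U$
for all $t$, and set
\begin{equation*}
H_T(u):=\int_0^T\!dt\,\|P(u_t+u\cdot\nabla u)\|,\qquad u\in\mc X_T .
\end{equation*}
Thus $H_T(u)$ is the least $L_1(0,T;L_2)$ norm of a force for which $u$
solves \eqref{e:1.1}, and the optimal force is smooth.

\subsection{Strain and rigid motions}
Let $Sw:=\frac12(\nabla w+\nabla w^{\mathsf T})$, in the sense of
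distributions in $\Omega$. By Korn's inequality \cite[Chap.~III]{DL}, if
$w$ and $Sw$ are in $L_2$, then $w\in H^1$ and
$\|w\|_{H^1}\le C(\|w\|+\|Sw\|)$. Put $\mc H^1:=\mc H\cap H^1$ and
\begin{equation*}
\mc K:=\{w\in\mc H^1\,:\,Sw=0\}\subset\mc U .
\end{equation*}
This is the finite dimensional space of rigid motions tangent to the
boundary. It consists of the constants on a torus and of the rigid
rotations in a disc or a ball, and it is trivial if $\Omega$ has no
continuous symmetry. Let $K$ be the orthogonal projection onto $\mc K$.
We call $Ku$ the \emph{momentum} of $u$. Korn's inequality and Rellich's
theorem give
\begin{equation}
\label{e:korn}
\|w-Kw\|\le C\|Sw\|,\qquad w\in\mc H^1 .
\end{equation}
For $u\in\mc U$ and $w\in\mc H^1$ we have
$\langle u\cdot\nabla u,w\rangle=-\int u\otimes u:Sw$. If $k\in\mc K$,
then $k\cdot\nabla k=-\frac12\nabla|k|^2$, so that
$\int k\otimes k:Sw=0$ for all $w\in\mc H^1$.

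Let $\mc W\subset\mc H^1$ be the space of $w\in\mc H$ with
$Sw\in L_\infty$, and let $\Lambda(w)$ be the essential supremum of the
largest eigenvalue of $Sw$. Since $Sw$ is traceless, $\Lambda(w)\ge0$
and
\begin{equation}
\label{e:lambda}
\|w-Kw\|+\|Sw\|_{L_\infty}\le C\Lambda(w),\qquad w\in\mc W .
\end{equation}

\subsection{Leray solutions with perfect slip}
We need the classical existence theorem for the Navier--Stokes equations
in the following form. It is obtained by the Galerkin method, as in
\cite[Chap.~III, \S3]{T}, with $\mc H^1$ as the energy space and with
Korn's inequality providing the $H^1$ bound.

\begin{theorem}
\label{t:leray}
Let $\nu>0$ and $v_0\in\mc U$. There is a weakly continuous
$v:[0,\infty)\to\mc H$, locally square integrable with values in
$\mc H^1$, such that $v(0)=v_0$,
\begin{equation*}
\sup_t\|v(t)\|\le\|v_0\|,\qquad
2\nu\int_0^\infty\!dt\,\|Sv\|^2\le\|v_0\|^2 ,
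\end{equation*}
and for each $w\in\mc H^1$ the function $\langle v,w\rangle$ is locally
absolutely continuous with
\begin{equation}
\label{e:ns}
\frac d{dt}\langle v,w\rangle=\int_\Omega (v\otimes v-\nu Sv):Sw .
\end{equation}
\end{theorem}
Taking $w\in\mc K$ in \eqref{e:ns} shows that $Kv(t)=Kv_0$.

\section{The quasi-potential}
\label{s:3}
The quasi-potential associated with $H_T$ is the function on
$\mc U\times\mc U$ given by
\begin{equation*}
V(u_i,u_f):=\inf\{H_T(u)\,:\,T>0,\ u\in\mc X_T,\ u(0)=u_i,\ u(T)=u_f\} .
\end{equation*}
All competitors are smooth, also when $d=3$, and both endpoints are
attained exactly.

\begin{theorem}
\label{t:main}
For all $u_i,u_f\in\mc U$,
\begin{equation}
\label{e:main}
V(u_i,u_f)=\Big[\|Ku_f-Ku_i\|^2+
\big(\|u_f-Ku_f\|-\|u_i-Ku_i\|\big)^2\Big]^{1/2} .
\end{equation}
In particular $V(u_i,u_f)=0$ if and only if $u_i$ and $u_f$ have the
same energy and the same momentum.
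\end{theorem}

If $\Omega$ has no continuous symmetry, the formula reads
$V(u_i,u_f)=\big|\|u_f\|-\|u_i\|\big|$, and so $V(u,-u)=0$ for every
$u$. This is the case of an ellipse that is not a disc.

\begin{corollary}
\label{c:inv}
Let $I:\mc U\to\bb R$ be Lipschitz for the $L_2$ norm, and nonincreasing
along smooth solutions to \eqref{e:1.1} with $f=0$. Then $I(u)$ depends
only on $\|u\|$ and $Ku$.
\end{corollary}

The forces we construct are small in $L_2$, while their curl is not
controlled. There is therefore no conflict with Kelvin's theorem or with
Arnold stability. They act during the whole time interval, and we make
no claim about perturbations of the initial datum alone.

\begin{remark}
\label{r:tri}
For $u_1,u_2,u_3\in\mc U$,
\begin{equation*}
V(u_1,u_2)\le\|u_2-u_1\|,\qquad V(u_1,u_3)\le V(u_1,u_2)+V(u_2,u_3) .
\end{equation*}
Hence $V$ is $1$-Lipschitz in each argument for the $L_2$ norm.
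\end{remark}
\begin{proof}
The affine path from $u_1$ to $u_2$ in time $T$ costs at most
$\|u_2-u_1\|+CT$, and $T$ is arbitrary. The concatenation of two paths
is Lipschitz and piecewise smooth in time, with values in every
$C^j(\overline\Omega)$. Smoothing it in time near the junction changes
the cost as little as we wish, by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}
\label{s:4}
The lower bound comes from the balance laws.

\begin{lemma}
\label{l:lower}
$V(u_i,u_f)$ is at least the right hand side of \eqref{e:main}.
\end{lemma}
\begin{proof}
Let $u\in\mc X_T$ and $f=P(u_t+u\cdot\nabla u)$. The field
$u\cdot\nabla u$ is orthogonal to $u$ and to $\mc K$. Therefore
\begin{equation*}
\frac d{dt}Ku=Kf,\qquad
\frac12\frac d{dt}\|u-Ku\|^2=\langle f-Kf,u-Ku\rangle .
\end{equation*}
The Lipschitz curve $t\mapsto(Ku,\|u-Ku\|)$ in $\mc K\times\bb R$ thus
has speed at most $\|f\|$ almost everywhere.
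\end{proof}

For the upper bound we use paths that may be far from solving the Euler
equations, but whose defect is controlled by a reserve of energy.

\begin{definition}
Let $E>0$. A path $u\in\mc X_T$ is \emph{$E$-admissible} if
$\|u(t)\|^2<E$ for all $t$, and there is $\theta\in(0,1)$ such that
\begin{equation}
\label{e:adm}
\langle u_t+u\cdot\nabla u,w\rangle\le\theta\,(E-\|u\|^2)\,\Lambda(w)
\end{equation}
for all $t\in[0,T]$ and $w\in\mc W$.
\end{definition}

\begin{lemma}
\label{l:reverse}
Let $u_i,u_f\in\mc U$ satisfy $Ku_i=Ku_f$ and $\|u_i\|=\|u_f\|$. For
each $\gamma>0$ there are $T>0$ and a $(\|u_i\|^2+\gamma)$-admissible
$u\in\mc X_T$ such that $\|u(0)-u_i\|\le\gamma$ and
$\|u(T)-u_f\|\le\gamma$.
\end{lemma}

Most of the work lies in the next lemma, which is proved in
Section~\ref{s:5}. It says that along an admissible path one pays only
for creating the reserve at the start and for removing it at the end.

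\begin{lemma}
\label{l:realize}
If $u\in\mc X_T$ is $E$-admissible, then
\begin{equation*}
V(u(0),u(T))\le(E-\|u(0)\|^2)^{1/2}+(E-\|u(T)\|^2)^{1/2} .
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $u_i$ and $u_f$ have the same energy and momentum, we combine
Lemmata~\ref{l:reverse} and~\ref{l:realize} with Remark~\ref{r:tri} and
let $\gamma\to0$. This gives $V(u_i,u_f)=0$. In general, fix
$w\in\mc U$ with $Kw=0$ and $\|w\|=1$, and put
$\hat u:=Ku+\|u-Ku\|\,w$. Then $u$ and $\hat u$ have the same energy and
momentum, so
\begin{equation*}
V(u_i,u_f)\le V(\hat u_i,\hat u_f)\le\|\hat u_f-\hat u_i\| .
\end{equation*}
The last quantity is the right hand side of \eqref{e:main}, and
Lemma~\ref{l:lower} gives equality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:reverse}]
Let $k:=Ku_i$ and $E_0:=\|u_i\|^2$. Constants may depend on $\Omega$,
$u_i$ and $u_f$, but not on the parameter $\nu\in(0,1)$.

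\textit{Step 1: Relaxation and time reversal.}
Let $v^i$ and $v^f$ be given by Theorem~\ref{t:leray}, with data $u_i$
and $-u_f$. By \eqref{e:korn} the function $\|v^i-k\|^2+\|v^f+k\|^2$ is
integrable on $(0,\infty)$, so it is at most $\nu$ at some time
$T_1\ge1$. Put $T_2:=2T_1+1$ and
\begin{equation*}
v(t):=
\begin{cases}
v^i(t) & \text{if $0\le t\le T_1$}\\
(T_1+1-t)\,v^i(T_1)-(t-T_1)\,v^f(T_1) & \text{if $T_1\le t\le T_1+1$}\\
-v^f(T_2-t) & \text{if $T_1+1\le t\le T_2$.}
\end{cases}
\end{equation*}
This weakly continuous path joins $u_i$ to $u_f$, with $Kv=k$ and
$\|v\|^2\le E_0$. We claim that for all $w\in\mc W$
\begin{equation}
\label{e:defect}
\frac d{dt}\langle v,w\rangle\le\int_\Omega v\otimes v:Sw
+\omega(t)\Lambda(w),\qquad \int_0^{T_2}\!dt\,\omega^2\le C\nu ,
\end{equation}
with $\omega$ independent of $w$. On the first interval $v$ satisfies
\eqref{e:ns}, and on the last one it satisfies \eqref{e:ns} with $-\nu$
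in place of $\nu$. On both we can take $\omega=C\nu\|Sv\|$. On the middle
interval $Kv_t=0$ and $\|v_t\|+\|v-k\|\le C\sqrt\nu$. Since
$\int k\otimes k:Sw=0$, by \eqref{e:lambda} we can take
$\omega=C\sqrt\nu$ there.

Using \eqref{e:ns} with $w=u_i$, we also have for $t\le1$
\begin{equation}
\label{e:start}
\|v(t)-u_i\|^2\le2\langle u_i-v(t),u_i\rangle\le C\sqrt t ,
\end{equation}
and in the same way $\|v(T_2-t)-u_f\|^2\le C\sqrt t$.

\textit{Step 2: Smoothing.}
Let a bar denote convolution in time with a standard mollifier supported
in $[-\tau,\tau]$, and work on $[\tau,T_2-\tau]$. By \eqref{e:start} we
can fix $\tau<1/2$, independently of $\nu$, so that the endpoints of
$\bar v$ are within $\gamma/2$ of $u_i$ and $u_f$. We then fix $\nu$ so
small that $\bar\omega\le C(\nu/\tau)^{1/2}\le\gamma/4$. The matrix field
$\overline{v\otimes v}-\bar v\otimes\bar v$ is positive semidefinite,
and the integral of its trace is at most $E_0-\|\bar v\|^2$. Hence
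\eqref{e:defect} gives
\begin{equation*}
\langle\bar v_t,w\rangle-\int_\Omega\bar v\otimes\bar v:Sw
\le(E_0-\|\bar v\|^2+\gamma/4)\,\Lambda(w) .
\end{equation*}
Let $u$ be the orthogonal projection of $\bar v$ onto a finite
dimensional subspace of $\mc U$ containing $\mc K$. The subspace can be
chosen so that $u$ is arbitrarily close to $\bar v$ in
$C^1([\tau,T_2-\tau];\mc H)$. Moreover $\|u\|\le\|\bar v\|$ and
$K(u_t-\bar v_t)=0$. By \eqref{e:lambda} we can thus arrange that the
endpoints of $u$ are within $\gamma$ of $u_i$ and $u_f$, and that
\begin{equation*}
\langle u_t+u\cdot\nabla u,w\rangle\le(E_0-\|u\|^2+\gamma/2)\,\Lambda(w) .
\end{equation*}
After a shift of time, this implies \eqref{e:adm} with $E=E_0+\gamma$
and $\theta=(E_0+\gamma/2)/(E_0+\gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:inv}]
Let $u\in\mc X_T$, $f=P(u_t+u\cdot\nabla u)$ and $t<T$. The unforced
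equations have a smooth solution $v$ with $v(0)=u(t)$ for a short time
\cite{EM}, and $u(t+h)-v(h)=hf(t)+o(h)$ in $L_2$. The Lipschitz function
$I(u(t))$ therefore has derivative at most $\mathrm{Lip}(I)\|f(t)\|$
almost everywhere. It follows that
$I(u_f)-I(u_i)\le\mathrm{Lip}(I)\,V(u_i,u_f)$. Exchanging $u_i$ and $u_f$
and using Theorem~\ref{t:main} concludes the proof.
\end{proof}

\section{Proof of Lemma~\ref{l:realize}}
\label{s:5}
We first estimate the cost of a fine stack of layers of two fluids
(Lemma~\ref{l:layers}). We then send a packet of such layers around a
closed track, obtaining a movable source of stress
(Lemma~\ref{l:packet}). Finally we show that by moving this source
quickly one produces all the forces allowed by \eqref{e:adm}.

In the first lemma the layers are level sets of $\varphi$. One fluid
occupies the volume fraction $\alpha$ and slides along the layers with
velocity $b$ relative to the mean flow $u$. The point is that a relative
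acceleration normal to the layers is supplied by the pressure, and costs
nothing.

\begin{lemma}
\label{l:layers}
Let $u\in\mc X_T$ and let $O$ be relatively open in $[0,T]\times\Omega$.
Let $\varphi\in C^\infty(O)$, $b\in C^\infty(O;\bb R^d)$ and
$\alpha\in C^\infty_{\mathrm c}(O)$ satisfy $0\le\alpha\le1/2$,
$\nabla\varphi\neq0$ and
\begin{equation}
\label{e:constraints}
\varphi_t+u\cdot\nabla\varphi=0,\qquad b\cdot\nabla\varphi=0,\qquad
\alpha_t+\dv\big(\alpha(u+b)\big)=0 .
\end{equation}
Let $\Pi$ be the pointwise orthogonal projection onto
$(\nabla\varphi)^\perp$, and set
\begin{gather*}
u^+:=u+b,\qquad u^-:=u-\frac{\alpha b}{1-\alpha},\qquad
A^\pm:=u^\pm_t+u^\pm\cdot\nabla u^\pm,\\
R:=\frac{\alpha}{1-\alpha}\,b\otimes b,\qquad
\kappa(t):=\Big(\int_\Omega\tr R\Big)^{1/2} .
\end{gather*}
Then
\begin{multline*}
V(u(0),u(T))\le\kappa(0)+\kappa(T)\\
+\int_0^T\!dt\,\Big[\|P(u_t+u\cdot\nabla u+\dv R)\|
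+\|\sqrt\alpha\,\Pi(A^+-A^-)\|\Big] .
\end{multline*}
\end{lemma}

\begin{proof}
\textit{Step 1: A smooth oscillating flow.}
Fix $\eta\in(0,1/4)$. Let $J$ be the distribution function of an even
mollifier supported in $[-\eta,\eta]$, with $J'\le C/\eta$. For
$|y|\le1/2$ put
\begin{equation*}
\chi(\alpha,y):=J(y+\alpha/2)-J(y-\alpha/2)-\alpha,\qquad
\Theta(\alpha,y):=\int_0^y\!dy'\,\chi(\alpha,y') .
\end{equation*}
Both extend to smooth $1$-periodic functions of $y$ with zero mean, and
both vanish when $\alpha=0$. With $\tilde b:=b/(1-\alpha)$, define the
following functions of $(t,x,y)$, extended by zero outside $O$:
\begin{equation*}
W:=\chi\,\tilde b,\qquad
B:=\Theta\,\frac{\tilde b\otimes\nabla\varphi
-\nabla\varphi\otimes\tilde b}{|\nabla\varphi|^2} .
\end{equation*}
We use the convention $(\dv B)_i=\sum_j\partial_jB_{ij}$. Since $B$ is
antisymmetric and $\partial_yB\,\nabla\varphi=W$, the field
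\begin{equation*}
U^N:=u+N^{-1}\dv\big[B(t,x,N\varphi)\big]
=u+\big(W+N^{-1}\dv_xB\big)\big|_{y=N\varphi}
\end{equation*}
belongs to $\mc X_T$. Antisymmetry also gives
$\nabla\varphi\cdot\dv_xB=-\dv_x(\Theta\tilde b)$. So by
\eqref{e:constraints},
$(\partial_t+U^N\cdot\nabla)(N\varphi)=-\dv_x(\Theta\tilde b)$, and
\begin{gather*}
U^N_t+U^N\cdot\nabla U^N=\mc A(t,x,N\varphi)+O(N^{-1}),\\
\mc A:=\big[\partial_t+(u+W)\cdot\nabla_x
-\dv_x(\Theta\tilde b)\,\partial_y\big](u+W) .
\end{gather*}
Let $\mc A_0$ be the mean of $\mc A$ in $y$. The difference
$\mc A-\mc A_0$ is supported over the support of $\alpha$, and its normal
component has the form $\partial_y\pi\,\nabla\varphi$, with $\pi$
periodic in $y$ and supported over the same set. Evaluated at
$y=N\varphi$, this component equals
$\nabla[N^{-1}\pi(t,x,N\varphi)]+O(N^{-1})$, and $P$ annihilates the
gradient. As $\nabla\varphi\ne0$, averaging over the fast phase yields
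\begin{equation}
\label{e:Nlimit}
\limsup_{N\to\infty}H_T(U^N)\le\int_0^T\!dt\,
\Big[\|P\mc A_0\|+\|\Pi(\mc A-\mc A_0)\|_{L_2(dx\,dy)}\Big]
\end{equation}
and $\|U^N(t)-u(t)\|\to\|W(t)\|_{L_2(dx\,dy)}$ for each $t$.

\textit{Step 2: Sharp interfaces.}
As $\eta\to0$, $u+W$ tends to $u^+$ for $|y|<\alpha/2$ and to $u^-$ for
$\alpha/2<|y|\le1/2$. In particular $\|W(t)\|_{L_2(dx\,dy)}\to\kappa(t)$.
We claim that $\mc A$ converges in $L_2(dt\,dx\,dy)$ to the function
equal to $A^+$ and $A^-$ on these two sets.

Put $\delta_\pm:=J'(y\mp\alpha/2)$. Then
\begin{gather*}
\partial_\alpha\chi=\tfrac12(\delta_++\delta_-)-1,\qquad
\partial_y\chi=\delta_--\delta_+,\\
\partial_\alpha\Theta=\tfrac12\big[J(y+\alpha/2)+J(y-\alpha/2)-1\big]-y .
\end{gather*}
The terms of $\mc A$ that do not contain $\delta_\pm$ are uniformly
bounded and converge almost everywhere to the claimed limit. The term
containing $\delta_+$ is $\delta_+D\,\tilde b$, where
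\begin{equation*}
D:=\tfrac12\big(\alpha_t+u\cdot\nabla\alpha
+\chi\,\tilde b\cdot\nabla\alpha\big)+\dv_x(\Theta\tilde b) .
\end{equation*}
Substituting
$\alpha_t+u\cdot\nabla\alpha=-\dv\big(\alpha(1-\alpha)\tilde b\big)$, we
find
\begin{equation*}
D=\Big[\Theta-\frac{\alpha(1-\alpha)}2\Big]\dv\tilde b
+\Big[J\Big(y+\frac\alpha2\Big)-1+\frac\alpha2-y\Big]
\tilde b\cdot\nabla\alpha .
\end{equation*}
On the support of $\delta_+$ we have $|y-\alpha/2|\le\eta$. There the
first bracket is $O(\eta)$. The second one is bounded, and it is
$O(\eta)$ when $\alpha\ge2\eta$. Since $\alpha$ is smooth, nonnegative
and compactly supported, $|\nabla\alpha|^2\le C\alpha$. Therefore
\begin{equation*}
\int\!dy\,|\delta_+D|^2\le
C\eta+C\eta^{-1}|\nabla\alpha|^2\,\mathbf 1_{\{\alpha<2\eta\}}
\le C\eta+C\,\mathbf 1_{\{0<\alpha<2\eta\}} ,
\end{equation*}
and the integral of the right hand side in $(t,x)$ tends to zero. The
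term containing $\delta_-$ is obtained from this one by $y\mapsto-y$.
The claim follows.

Consequently $\mc A_0\to\alpha A^++(1-\alpha)A^-$. This limit equals
$u_t+u\cdot\nabla u+\dv R$, because $\alpha$ and $1-\alpha$ satisfy the
continuity equations with velocities $u^+$ and $u^-$, and
$\alpha u^++(1-\alpha)u^-=u$. The second norm in \eqref{e:Nlimit}
converges in $L_2(dt)$ to $\|\sqrt{\alpha(1-\alpha)}\,\Pi(A^+-A^-)\|$.
We conclude by Remark~\ref{r:tri}, letting first $N\to\infty$ and then
$\eta\to0$.
\end{proof}

We next describe the track. Its lanes must all have the same length, so
that a packet comes back undistorted after each lap, and this is why we
use a figure eight.

Fix $\theta\in(0,1)$. For $\zeta>0$, let $\Gamma(\sigma)$ be the
arclength parametrization of the curve $t\mapsto(\sin t,\zeta\sin2t)$,
placed in the plane of the first two coordinates, and let $L$ be its
length. Write $\Gamma'=(\cos\vartheta,\sin\vartheta)$. The tangent never
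equals $(0,1)$, so $\vartheta$ is $L$-periodic. The $d\times d$ matrix
\begin{equation*}
\Sigma:=\frac1L\int_0^L\!d\sigma\,\Gamma'\otimes\Gamma'
\end{equation*}
has eigenvalues $1-\beta$ and $\beta$, together with $0$ if $d=3$, and
$\beta\to0$ as $\zeta\to0$. We fix $\zeta$ so that
$\theta':=1-d\beta/(d-1)\ge\theta$. Averaging over the rotations about
the leading eigenvector shows that, for every unit vector $e$,
\begin{equation}
\label{e:hull}
\theta'\,e\otimes e+\frac{1-\theta'}d\,\mathrm{Id}\in
\mathrm{conv}\{Q\Sigma Q^{\mathsf T}\,:\,Q\in SO(d)\} .
\end{equation}

For small $a_1$, the parallel curve
$\Gamma+a_1(-\sin\vartheta,\cos\vartheta)$ has derivative
$(1-a_1\vartheta')\Gamma'$, and so it has the arclength parameter
$a_d:=\sigma-a_1\vartheta(\sigma)$. If $d=2$, let $X(a_1,a_d)$ be the
corresponding point of this curve. If $d=3$, let $X(a_1,a_2,a_d)$ be that
point translated by $(0,0,a_2)$. On a neighborhood of the $a_d$-axis,
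$X$ is a local diffeomorphism, $L$-periodic in $a_d$, with
$|\partial_dX|=1$. Moreover on every lane
\begin{equation}
\label{e:lanes}
\frac1L\int_0^L\!da_d\,\partial_dX\otimes\partial_dX=\Sigma .
\end{equation}
Indeed $\Gamma'\otimes\Gamma'$ is a function of the periodic angle
$\vartheta$, so the integral of $\vartheta'\,\Gamma'\otimes\Gamma'$ over
a period vanishes.

Let $e_d$ be the last coordinate vector. Choose $\rho>0$ such that
$a\mapsto X(a+se_d)$ is an embedding of $\{|a|\le3\rho\}$ for every $s$,
and choose a smooth probability density $\mu$ supported in
$\{|a|<\rho\}$. A dilation, with $L$, $\rho$ and $\mu$ rescaled
accordingly, preserves all these properties and the matrix $\Sigma$.
For each small $r>0$ we may thus assume that $\rho\le r$ and $|X|<r$.

The positions of the track form the manifold
\begin{equation*}
\mc P_r:=\{z\in\Omega\,:\,\dist(z,\partial\Omega)>r\}\times SO(d) ,
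\end{equation*}
which is connected for small $r$. For $p=(z,Q)\in\mc P_r$ put
$X_p:=z+QX$. Let $m_p(s,\cdot)$ be the smooth matrix field, compactly
supported in $\Omega$, such that for all continuous matrix fields $G$
\begin{equation*}
\int_\Omega m_p(s,\cdot):G=\int\!da\,\mu(a)\,
\big[\partial_dX_p\otimes\partial_dX_p:G(X_p)\big](a+se_d) .
\end{equation*}
Finally set
\begin{equation*}
M_p:=\frac1L\int_0^L\!ds\,m_p(s,\cdot),\qquad F_p:=-P\dv M_p\in\mc U .
\end{equation*}
The field $M_p$ is positive semidefinite, is supported in the ball of
radius $r$ about $z$, and has integral $Q\Sigma Q^{\mathsf T}$.

\begin{lemma}
\label{l:packet}
Let $u\in\mc X_T$, and let $c:[0,T]\to(0,\infty)$ and
$p:[0,T]\to\mc P_r$ be smooth. Then, with an absolute constant $C_0$,
\begin{multline*}
V(u(0),u(T))\le c(0)+c(T)+\int_0^T\!dt\,
\Big[\|P(u_t+u\cdot\nabla u)-c^2F_p\|\\
+|\dot c+c\,\langle F_p,u\rangle|
+C_0\,r\,c\,\|\nabla^2u\|_{L_\infty}\Big] .
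\end{multline*}
\end{lemma}

It is essential that $\dot p$ does not appear in this bound. In the
proof, the packet has volume $\eps^2$ and speed $c/\eps$, so that its
$L_2$ norm is $c$. The layers have to be carried by the mean flow, but
only while the packet is passing. We can therefore lay them afresh ahead
of the packet, and their deformation does not accumulate.

\begin{proof}
Extend $u$, $c$ and $p$ smoothly to a slightly larger time interval. Let
$\eps>0$ be small and put $s(t):=\eps^{-1}\int_0^tc$. We call a function
of $(\eps,t,s)$ and of a space variable \emph{regular} if it is smooth up
to $\eps=0$ and $L$-periodic in $s$. Regular functions are evaluated at
$s=s(t)$, so the time derivative acts on them as
$\partial_t+\eps^{-1}c\,\partial_s$. All the data other than $\eps$ are
fixed, and the constants in $O(\cdot)$ may depend on them.

\textit{Step 1: The mean flow.}
Define
\begin{equation}
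\label{e:u1}
u^\eps:=u+\eps u_1,\qquad
u_1(t,s):=-c(t)\int_0^s\!ds'\,P\dv\big(m_{p(t)}(s',\cdot)-M_{p(t)}\big) .
\end{equation}
Then $u_1$ is regular, $u^\eps\in\mc X_T$, and
\begin{equation}
\label{e:mean}
P\big(u^\eps_t+u^\eps\cdot\nabla u^\eps+c^2\dv m_p\big)
=P(u_t+u\cdot\nabla u)-c^2F_p+O(\eps) .
\end{equation}

\textit{Step 2: The layers and the packet.}
From now on write
\begin{equation*}
X(t,a):=X_{p(t)}(a),\qquad \xi:=\partial_dX,\qquad v:=\partial_tX-u(t,X) .
\end{equation*}
A prime denotes $\partial_d$. If $d=3$ we also write $n:=\partial_2X$.
This unit vector depends only on $t$ and is orthogonal to $\xi$, and
$\xi$ does not depend on $a_2$. Unless otherwise indicated, $X$, $\xi$,
$v$ and their derivatives are evaluated at $(t,a+se_d)$.

Let $\tau$ be the inverse function of $t\mapsto s(t)$. Let
$t\mapsto Z(t,a)$ be the trajectory of $u^\eps$ that passes through the
point $X(\tau(a_d),a)$ at time $\tau(a_d)$. For $|a|\le3\rho$ the time
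$\tau(s(t)+a_d)$ is a smooth function of $(\eps,t,a_d)$, equal to
$t+\eps a_d/c+O(\eps^2)$. Use $t+\eps t'$ as the time variable in the
equation of the trajectory. Then $s(t+\eps t')-s(t)$ is smooth in
$(\eps,t,t')$, and we obtain an equation with regular coefficients on a
bounded interval of $t'$. Hence $Z(t,a+se_d)$ is regular, and
\begin{equation*}
Z(t,a+se_d)=X+\eps\,\frac{a_d}c\,v+O(\eps^2) .
\end{equation*}

Let $h(t,s,a)\in\bb R^d$ be smooth and $L$-periodic in $s$, with
$h_1=0$. It will be chosen in Step~3, independently of $\eps$. The
position of the particle with label $a$, $|a|\le2\rho$, is defined as
\begin{equation*}
Y(t,a):=Z(t,a+\eps h+se_d)=X+\eps Y_1+O(\eps^2) ,
\end{equation*}
where
\begin{equation*}
Y_1=\frac{a_d}c\,v+\sum_{j=2}^dh_j\,\partial_jX .
\end{equation*}
The function $Y$ is regular. For small $\eps$, the maps $Y(t,\cdot)$ and
$Z(t,\cdot+se_d)$ are embeddings, being $C^1$-close to a compact family
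of embeddings. On $O:=\{(t,Y(t,a))\,:\,0\le t\le T,\ |a|<2\rho\}$ define
\begin{equation*}
\varphi(t,Y):=a_1,\qquad u^+(t,Y):=\dot Y,\qquad
\alpha(t,Y):=\frac{\eps^2\mu(a)}{|\det\nabla_aY|} ,
\end{equation*}
where the dot is the full time derivative, and put $b:=u^+-u^\eps$.

By construction $\varphi$ is transported by $u^+$, and $\alpha$
satisfies the continuity equation with velocity $u^+$. Since $h_1=0$,
$\varphi$ is also the first component of the inverse of $Z(t,\cdot)$, so
it is transported by $u^\eps$ as well. Therefore \eqref{e:constraints}
holds with $u^\eps$ in place of $u$. In the notation of
Lemma~\ref{l:layers}, the functions $\eps^{-2}\alpha$, $\eps b$ and
$\eps^{-1}(u^--u)$ are regular, and $\eps b(t,Y)=c\,\xi+O(\eps)$. It
follows that
\begin{equation}
\label{e:orders}
\|R-c^2m_p\|_{C^1(\overline\Omega)}=O(\eps),\qquad
\kappa=c+O(\eps),\qquad A^-=O(1) .
\end{equation}

\textit{Step 3: The acceleration along the layers.}
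We have $A^+(t,Y)=\ddot Y$ and
\begin{equation*}
\ddot Y=\eps^{-2}c^2\xi'
+\eps^{-1}\big(\dot c\,\xi+2c\,\partial_t\xi+c^2\partial_s^2Y_1\big)+O(1) .
\end{equation*}
The tangent space of a layer is spanned by the vectors
$\partial_jY=\partial_jX+\eps\,\partial_jY_1+O(\eps^2)$, $2\le j\le d$,
which are orthonormal up to $O(\eps)$. Since $\xi'\cdot\partial_jX=0$ for
these $j$, we get $\ddot Y\cdot\partial_jY=\eps^{-1}G_j+O(1)$, where
\begin{equation*}
G_j=\big(\dot c\,\xi+2c\,\partial_t\xi+c^2\partial_s^2Y_1\big)
\cdot\partial_jX+c^2\,\xi'\cdot\partial_jY_1 .
\end{equation*}
Insert the expression of $Y_1$. The two terms with an undifferentiated
$h_d$ cancel, because $\xi''\cdot\xi+|\xi'|^2=0$. Using also
$\partial_t\xi\cdot\xi=0$, we obtain $G_j=c^2\partial_s^2h_j+g_j$, with
\begin{equation*}
g_d=\dot c+c\,\xi'\cdot v+c\,a_d\,(v'\cdot\xi)'
\end{equation*}
and, if $d=3$,
\begin{equation*}
g_2=2c\,\partial_t\xi\cdot n+c\,a_d\,
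\big[v''\cdot n+\xi'\cdot\big(\dot n-(n\cdot\nabla)u(t,X)\big)\big] .
\end{equation*}
Let a bar denote the mean over a period in $s$. We choose $h_j$ as the
periodic solution with zero mean of $c^2\partial_s^2h_j=\bar g_j-g_j$.
Then $G_j=\bar g_j$.

To compute $\bar g_d$, we integrate by parts and use
$v'=\partial_t\xi-(\xi\cdot\nabla)u(t,X)$. This gives
\begin{equation*}
\bar g_d=\dot c+c\;\overline{\xi\otimes\xi:Su(t,X)} .
\end{equation*}
By \eqref{e:lanes}, for every label the last mean differs from
$Q\Sigma Q^{\mathsf T}:Su(t,z)$ by at most $Cr\|\nabla^2u\|_{L_\infty}$,
with $C$ absolute. Its average with respect to $\mu$ is
$\langle F_p,u\rangle$.

In $g_2$, the vectors $\partial_t\xi$, $v''$ and $\xi'$ have zero mean,
while $n$ and $\dot n$ do not depend on $s$. After one more integration
by parts,
\begin{equation*}
\bar g_2=c\,a_d\;
\overline{\xi\cdot\big[(\xi\cdot\nabla)(n\cdot\nabla)u\big](t,X)} .
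\end{equation*}
Since $|a_d|\le r$ on the support of $\mu$, we conclude that there
\begin{equation}
\label{e:G}
\sum_{j=2}^d|G_j|\le|\dot c+c\,\langle F_p,u\rangle|
+C_0\,r\,c\,\|\nabla^2u\|_{L_\infty} .
\end{equation}

\textit{Step 4: The cost.}
We have $|\Pi A^+|\le\eps^{-1}\sum_j|G_j|+O(1)$ and
$\int_\Omega\alpha=\eps^2$. Together with \eqref{e:orders}, this bounds
$\|\sqrt\alpha\,\Pi(A^+-A^-)\|$ by the right hand side of \eqref{e:G}
plus $O(\eps)$. We apply Lemma~\ref{l:layers} to $u^\eps$, and use
\eqref{e:mean} and \eqref{e:orders} for the remaining terms. Since
$\|u^\eps-u\|=O(\eps)$, the statement follows from Remark~\ref{r:tri} as
$\eps\to0$.
\end{proof}

Let $\mc C_r\subset\mc H$ be the convex hull of
$\{F_p\,:\,p\in\mc P_r\}$.

\begin{lemma}
\label{l:hull}
Let $g\in\mc H$ satisfy $\langle g,w\rangle\le\theta\Lambda(w)$ for all
$w\in\mc W$. Then $\dist(g,\mc C_r)\to0$ as $r\to0$.
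\end{lemma}
\begin{proof}
Otherwise there are $\delta>0$, a sequence $r\to0$ and unit vectors
$w_r\in\mc H$ such that
\begin{equation}
\label{e:sep}
\langle F_p,w_r\rangle\le\langle g,w_r\rangle-\delta
\qquad\text{for all $p\in\mc P_r$.}
\end{equation}
We may assume that $w_r$ converges weakly to some $w\in\mc H$. Put
$\ell:=\langle g,w\rangle-\delta$. Fix $Q\in SO(d)$ and a probability
density $\psi\in C_{\mathrm c}^\infty(\Omega)$. As $r\to0$, the
convolutions $\int dz\,\psi(z)M_{(z,Q)}$ converge to
$\psi\,Q\Sigma Q^{\mathsf T}$ in $C^1$. Integrating \eqref{e:sep} against
$\psi(z)\,dz$ and passing to the limit, we get
$Q\Sigma Q^{\mathsf T}:Sw\le\ell$ in the sense of distributions.

Since $\tr Sw=0$, \eqref{e:hull} gives $\theta'\,e\otimes e:Sw\le\ell$
for every unit vector $e$. Completing $e$ to an orthonormal basis and
using the trace again, we also get
$\theta'\,e\otimes e:Sw\ge-(d-1)\ell$. Hence $w\in\mc W$ and
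$\theta\Lambda(w)\le\theta'\Lambda(w)\le\ell<\langle g,w\rangle$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:realize}]
Build the track with the constant $\theta$ of \eqref{e:adm}, and set
\begin{equation*}
c:=(E-\|u\|^2)^{1/2},\qquad g:=c^{-2}P(u_t+u\cdot\nabla u) .
\end{equation*}
Then $c$ is smooth and positive, and $\dot c=-c\,\langle g,u\rangle$.
Lemma~\ref{l:hull} applies to each $g(t)$. The set $g([0,T])$ is compact
in $\mc H$ and distance functions are $1$-Lipschitz, so the convergence
is uniform in $t$.

Given $\delta>0$, we can therefore fix a small $r<\delta$ such that
$\dist(g(t),\mc C_r)<\delta$ for all $t$. By a partition of unity in
time, there are $p_1,\ldots,p_I\in\mc P_r$ and smooth weights
$\pi_i(t)\ge0$ with sum $1$ such that
\begin{equation*}
\|g(t)-F(t)\|<\delta,\qquad F(t):=\sum_{i=1}^I\pi_i(t)F_{p_i} .
\end{equation*}

Fix a smooth closed curve in $\mc P_r$ through all the $p_i$. Divide
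$[0,T]$ into $N$ equal intervals. Let $p^N:[0,T]\to\mc P_r$ be a smooth
path that runs once around this curve in each interval, and that rests
at $p_i$ for a fraction $(1-N^{-1})\pi_i(t_0)$ of the interval starting
at $t_0$. For every continuous map $\Phi$ from $[0,T]\times\mc P_r$ to a
Banach space, we then have, uniformly in $t$,
\begin{equation*}
\int_0^t\!dt'\,\Phi(t',p^N(t'))\longrightarrow
\int_0^t\!dt'\sum_i\pi_i(t')\,\Phi(t',p_i) .
\end{equation*}
Define
\begin{equation*}
u^N(t):=u(t)+\int_0^t c^2\,(F_{p^N}-F),\qquad
c^N(t):=c(t)-\int_0^t c\,\langle F_{p^N}-F,u\rangle .
\end{equation*}
Then $u^N\in\mc X_T$, $u^N\to u$ in $C([0,T];C^2(\overline\Omega))$, and
$c^N\to c$ uniformly. In particular $c^N>0$ for large $N$. The fields
$F_{p^N}$ are bounded independently of $N$, so that uniformly in $t$
\begin{align*}
P(u^N_t+u^N\cdot\nabla u^N)-(c^N)^2F_{p^N}&=c^2(g-F)+o(1),\\
\dot c^N+c^N\langle F_{p^N},u^N\rangle&=c\,\langle F-g,u\rangle+o(1) .
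\end{align*}
We apply Lemma~\ref{l:packet} to $(u^N,c^N,p^N)$ and let $N\to\infty$.
By Remark~\ref{r:tri},
\begin{equation*}
V(u(0),u(T))\le c(0)+c(T)+\delta\int_0^T\!dt\,
\big[c^2+c\,\|u\|+C_0\,c\,\|\nabla^2u\|_{L_\infty}\big] .
\end{equation*}
The integral does not depend on $\delta$, which is arbitrary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A.~Agrachev, A.~Sarychev, \emph{Controllability of 2D Euler
and Navier--Stokes equations by degenerate forcing}, Comm. Math. Phys.
265 (2006).

\bibitem{AK} V.~I.~Arnold, B.~A.~Khesin, \emph{Topological Methods in
Hydrodynamics}, Springer, 1998.

\bibitem{BCM} G.~Bellettini, F.~Caselli, M.~Mariani,
\emph{Quasi-potentials of the entropy functionals for scalar
conservation laws}, arXiv:0903.4923 (2009).

\bibitem{B97} Y.~Brenier, \emph{A homogenized model for vortex sheets},
Arch. Rational Mech. Anal. 138 (1997).

\bibitem{B18} Y.~Brenier, \emph{The initial value problem for the Euler
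equations of incompressible fluids viewed as a concave maximization
problem}, Comm. Math. Phys. 364 (2018).

\bibitem{BCK} E.~Bru\`e, M.~Colombo, A.~Kumar, \emph{Flexibility of
two-dimensional Euler flows with integrable vorticity}, preprint (2024).

\bibitem{CL} A.~Cheskidov, X.~Luo, \emph{Sharp nonuniqueness for the
Navier--Stokes equations}, Invent. Math. 229 (2022).

\bibitem{Ch} C.~Cheverry, \emph{Cascade of phases in turbulent flows},
Bull. Soc. Math. France 134 (2006).

\bibitem{C96} J.-M.~Coron, \emph{On the controllability of 2-D
incompressible perfect fluids}, J. Math. Pures Appl. 75 (1996).

\bibitem{DS} C.~De Lellis, L.~Sz\'ekelyhidi Jr., \emph{On admissibility
criteria for weak solutions of the Euler equations}, Arch. Ration. Mech.
Anal. 195 (2010).

\bibitem{DL} G.~Duvaut, J.-L.~Lions, \emph{Inequalities in Mechanics and
Physics}, Springer, 1976.

\bibitem{EM} D.~Ebin, J.~Marsden, \emph{Groups of diffeomorphisms and
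the motion of an incompressible fluid}, Ann. of Math. 92 (1970).

\bibitem{EL} T.~Eiter, R.~Lasarzik, \emph{Existence of
energy-variational solutions to hyperbolic conservation laws}, Calc.
Var. Partial Differential Equations 63 (2024).

\bibitem{G00} O.~Glass, \emph{Exact boundary controllability of 3-D
Euler equation}, ESAIM Control Optim. Calc. Var. 5 (2000).

\bibitem{KKP} B.~Khesin, S.~Kuksin, D.~Peralta-Salas, \emph{KAM theory
and the 3D Euler equation}, Adv. Math. 267 (2014).

\bibitem{S99} A.~Shnirelman, \emph{On the $L^2$-instability and
$L^2$-controllability of steady flows of an ideal incompressible fluid},
Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1999).

\bibitem{S00} A.~Shnirelman, \emph{On the $L^2$-instability of fluid
flows}, S\'eminaire \'Equations aux D\'eriv\'ees Partielles, \'Ecole
Polytechnique (1999--2000).

\bibitem{SW} L.~Sz\'ekelyhidi Jr., E.~Wiedemann, \emph{Young measures
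generated by ideal incompressible fluid flows}, Arch. Ration. Mech.
Anal. 206 (2012).

\bibitem{T} R.~Temam, \emph{Navier--Stokes Equations: Theory and
Numerical Analysis}, North-Holland, 1977.

\end{thebibliography}
\end{document}
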